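\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Existence time $\e^{-10}$ in fKdV]{Existence time of order $\e^{-10}$ for the fractional Korteweg--de~Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $u_t+uu_x-|D|^\alpha u_x=0$ with $-1<\alpha<1$, $\alpha\ne0$, Ehrnstr\"om and Wang showed that data of size $\e$ in $H^N(\R)$, $N\ge3$, give solutions that stay of size $\e$ for a time $\e^{-2}$. We raise this time to $\e^{-10}$, for the same values of $\alpha$ and all $N>\frac52$. No spatial decay or low-frequency condition is assumed. The proof combines modified energies with interaction Morawetz estimates for a partial normal form.
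\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the lifespan of small real solutions on the line to the fractional Korteweg--de~Vries (fKdV) equation
\begin{equation}\label{fkdv}
\partial_tu+u\partial_xu-|D|^\alpha\partial_xu=0,\qquad D=-i\partial_x .
\end{equation}

\subsection{The fKdV family}
The scale \eqref{fkdv} passes through the Burgers--Hilbert, inviscid Burgers and Benjamin--Ono equations at $\alpha=-1,0,1$. At $\alpha=-\frac12$ and $\alpha=\frac12$ it has the dispersion of gravity and capillary waves on deep water. Linares, Pilod and Saut \cite{LPS} used it to study the effect of weak dispersion on a hyperbolic nonlinearity. The flow conserves the $L^2$-norm and commutes with the scaling
\begin{equation}\label{scaling}
u\mapsto K^\alpha u(K^{1+\alpha}t,Kx).
\end{equation}
It is globally well-posed in the energy space for $\alpha>\frac67$ \cite{MPV}, while for negative $\alpha$ large smooth solutions can form singularities \cite{CCG,HT}. For $\alpha<\frac13$ both the $L^2$-norm and the energy are supercritical.

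\subsection{Long-time existence}
For data of size $\e$, the classical energy method reaches the time $\e^{-1}$. Ehrnstr\"om and Wang \cite{EW} reached $\e^{-2}$ for $0<|\alpha|<1$ in $H^N$, $N\ge3$, and later treated equations of Whitham type \cite{EW2}. We know of no longer time for this range of $\alpha$ when the data are small only in a Sobolev space.

Such data have no uniform rate of decay, but dispersion can still be used through space-time norms. Zheng \cite{Z} obtained the time $\e^{-4}$ for two-dimensional gravity waves in this way; see \cite{HIT,PSTT} for lifespan bounds in other models. Ifrim and Tataru \cite{IT2} conjectured that one-dimensional flows with a conservative cubic nonlinearity live for a time $\e^{-8}$, and that this is sharp for generic focusing flows. They proved the lower bound for semilinear and quasilinear Schr\"odinger flows \cite{IT2,IT3}. We show that the quadratic equation \eqref{fkdv} passes this threshold.

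\subsection{Related works}
Normal forms for dispersive equations go back to Shatah \cite{Sh}. Our normal form is a truncation of the one in \cite{EW}. Our cubic energy is a frequency-localised version of the modified energy of \cite{HITW,EW}, and the higher corrections are in the spirit of the $I$-method \cite{CKSTT1}.

Interaction Morawetz estimates originate in \cite{CKSTT2}, with one-dimensional versions in \cite{CGT,PV}. We take from Ifrim and Tataru \cite{IT1,IT2,IT3,IT4} the plan of inserting corrected, frequency-localised densities into the interaction functional, and of measuring the resulting bilinear bounds with Tao's frequency envelopes \cite{T}. That plan has recently been carried out for three-dimensional gravity waves \cite{IPT}.

Below, $f\lesssim g$ means $f\le Cg$ with $C$ depending only on $\alpha$, $N$ and fixed cutoff functions, and $f\sim g$ means $f\lesssim g\lesssim f$.

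\begin{theorem}\label{main}
Let $-1<\alpha<1$, $\alpha\ne0$, and $N>\frac52$. There is $\e_*>0$ with the following property. If $u_0$ is real and
\[
\|u_0\|_{H^N(\R)}\le\e\le\e_*,
\]
then for some $T\gtrsim\e^{-10}$ the equation \eqref{fkdv} has a unique solution $u\in C([0,T];H^N)\cap C^1([0,T];H^{N-2})$ with $u(0)=u_0$, and
\[
\|u\|_{C([0,T];H^N(\R))}\lesssim\e .
\]
\end{theorem}

We do not prove that these solutions are global, and we do not claim that the exponent $10$ is optimal.

\subsection{Outline}
All estimates are made on time intervals of length $\e^{-8}$. On such an interval the energy at each frequency will change by $O(\e^4)$. Since the energy has size $\e^2$, one can pass through about $\e^{-2}$ intervals.

A narrow wave packet carries a second harmonic and a mean flow with it, and these spoil bilinear estimates between different frequencies. In \textbf{Section~\ref{s:nf}} we remove them by a bounded normal form $u\mapsto w$. \textbf{Section~\ref{s:multi}} introduces the best constants in bilinear $L^2$-bounds of size $\e$ for $u$ and of size $\e^2$ for $w$, and estimates multilinear forms in terms of them. In \textbf{Section~\ref{s:dens}} we construct approximate local conservation laws. They are used in \textbf{Section~\ref{s:int}} to show that the best constants are bounded.

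\textbf{Section~\ref{s:en}} contains the energy estimates. The resonant quintic and sextic interactions within one narrow band are too large to be estimated by their size. Their symbols are odd, which reflects the reversibility of \eqref{fkdv}, and this supplies the missing factor $\e^2$. The theorem is deduced in \textbf{Section~\ref{s:final}}.

\section{The normal-form transformation}\label{s:nf}

\subsection{Symbols and resonances}
Put
\[
\gamma=|\alpha|,\qquad \kappa=N-\tfrac32>1,\qquad \omega(\xi)=\xi|\xi|^\alpha,\qquad \tau_hf=f(\cdot+h),
\]
so that \eqref{fkdv} reads $\partial_tu=i\omega(D)u-\frac12\partial_xu^2$. Until Section~\ref{s:final}, $u\in C(I;H^\infty)$ is a real solution on an interval $I$. Norms are taken over $I\times\R$ unless a variable is indicated.

For $\xi\in\R^n$ write $\Sigma=\sum\xi_j$, $\Omega=\sum\omega(\xi_j)$ and $\xi_{ij}=\xi_i+\xi_j$. Let $k_1\ge\dots\ge k_n$ be the moduli $|\xi_j|$ in decreasing order. A symbol $p$ defines the form
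\[
[p](f_1,\dots,f_n)(x)=(2\pi)^{-n}\int p(\xi)e^{ix\Sigma}\prod\hat f_j(\xi_j)\,d\xi .
\]
We abbreviate $[p]=[p](u,\dots,u)$; here $p$ may be symmetrised. Then
\[
\partial_x[p]=[i\Sigma p],\qquad \partial_t[p]=[i\Omega p]+\N[p],
\]
where $\N$ replaces one argument at a time by $-\frac12\partial_xu^2$ and sums. Parity of symbols refers to $\xi\mapsto-\xi$, and $\N$ reverses it.

Let $W$ be the algebra of Fourier transforms of finite measures. Linear substitutions do not increase its norm. If $p\in W$, then $[p](f_1,\dots,f_n)$ is a superposition of products of translates of the $f_j$, with total weight $\|p\|_W$.

\begin{lemma}\label{wiener}
Let $F(\xi,s)$ be smooth, with compact support in $\xi$, and let $\zeta$ be a linear function of $\xi$. Then $F(\xi,|\zeta|^\gamma)=\sum_lG_l(\zeta)F_l(\xi)$, where the $G_l$ are even and $\sum_l\|G_l\|_W\|F_l\|_{C^j}<\infty$ for all $j$. In particular this symbol is in $W$, uniformly for bounded sets of linear functions $\zeta$.
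\end{lemma}

\begin{proof}
Let $G$ be $|\zeta|^\gamma$ times an even cutoff which equals one on the relevant range. Then $G\in H^\sigma$ for some $\sigma\in(\frac12,1)$. The characterisation of $H^\sigma$ by differences gives $\|e^{itG}-1\|_{H^\sigma}\lesssim|t|$, so $\|e^{itG}\|_W\lesssim1+|t|$. Now cut off $F$ in $s$ and expand it in a Fourier series in $s$.
\end{proof}

On the positive axis $\omega$ is strictly subadditive or strictly superadditive. This has two consequences.
\begin{itemize}
\item[(R1)] For $n=3$, one has $\Sigma=\Omega=0$ only if some $\xi_j$ vanishes.
\item[(R2)] $\Omega\ne0$ at $(1,1,1,-3)$, $(1,1,1,1,-4)$ and $(1,1,1,-1,-2)$.
\end{itemize}
Introduce the mean group velocity
\[
v(\xi,\eta)=\frac{\omega(\xi)+\omega(\eta)}{\xi+\eta}=\int_0^1\omega'(s\xi-(1-s)\eta)\,ds,
\]
and set $v_{ij}=v(\xi_i,\xi_j)$ and $d=v_{34}-v_{12}$. Then
\begin{equation}\label{Omega}
\begin{aligned}
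\Omega&=v_{12}\Sigma+\xi_3(|\xi_3|^\alpha-v_{12})&&(n=3),\\
\Omega&=v_{12}\Sigma+\xi_{34}\,d&&(n=4).
\end{aligned}
\end{equation}
For $\xi_1,\xi_3>0>\xi_2,\xi_4$, the function
\[
z=\int_0^1\!\!\int_0^1\omega''\big((1-t)(s\xi_1-(1-s)\xi_2)+t((1-s)\xi_3-s\xi_4)\big)\,ds\,dt
\]
is smooth, nonzero and homogeneous of degree $\alpha-1$. In this region
\begin{equation}\label{dz}
d=-\xi_{14}z\quad\text{and}\quad\Omega=\xi_{12}\xi_{14}z\qquad\text{when }\Sigma=0 .
\end{equation}

\subsection{A partial normal form}
Let $\chi$ be an even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. Let $\delta\in(0,\frac1{100})$ be a constant depending only on $\alpha$; it is fixed in Section~\ref{s:int}. Choose a smooth $\theta_0$ with $\theta_0(s)=\theta_0(-s)=\theta_0(1/s)$, equal to one for $\frac12\le|s|\le2$ and supported in $\frac14\le|s|\le4$. Define
\[
\theta(\xi_1,\xi_2)=\theta_0(\xi_1/\xi_2)\big(1-\chi(8|\xi|/\delta)\big),\qquad
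m=\frac{\theta}{2(v_{12}-|\xi_{12}|^\alpha)},
\]
and
\[
w=u+B,\qquad B=[m].
\]
The choice $\theta\equiv1$ would give the normal form of \cite{EW}. A direct calculation yields
\begin{equation}\label{weq}
\partial_tw-i\omega(D)w=-\tfrac12\partial_x[1-\theta]+\N B .
\end{equation}

\begin{proposition}\label{mbound}
The symbol $m$ is even and symmetric. When smoothly localised to $|\xi_1|\sim|\xi_2|\sim\sigma$ and $|\xi_{12}|\lesssim\mu$, where $0<\mu\lesssim\sigma$, it satisfies $\|m\|_W\lesssim\min(\sigma^{-\alpha},\mu^{-\alpha})$. In particular $\|m\|_W\lesssim\mu$ if $\mu\gtrsim1$.
\end{proposition}

\begin{proof}
By (R1), $m$ is smooth off the line $\xi_{12}=0$. Near that line put $s=|\xi_{12}|^\gamma$. Then $(v_{12}-|\xi_{12}|^\alpha)^{-1}$ equals $(v_{12}-s)^{-1}$ if $\alpha>0$, and $s(sv_{12}-1)^{-1}$ if $\alpha<0$. Use Lemma~\ref{wiener} and homogeneity. In the second case the factor $s$ contributes $\mu^\gamma$.
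\end{proof}

\section{The multilinear estimates}\label{s:multi}

\subsection{The control constants}
An \emph{envelope} is a positive function $a_\lambda$ of $\lambda>0$ such that $a_\lambda=1$ for $\lambda\le1$ and
\[
\lambda^Na_\lambda\le1,\qquad \lambda^Na_\lambda\le\max(\lambda/\mu,\mu/\lambda)\,\mu^Na_\mu\qquad(\lambda,\mu\ge1).
\]
We call $u$ \emph{$\e$-controlled} if, for some envelope,
\[
\|1_{|D|\ge\lambda}u(t)\|_{L^2_x}\le\e a_\lambda\qquad(\lambda>0,\ t\in I).
\]
In Sections~\ref{s:multi}--\ref{s:en} we assume this, with $\e\le1$ and $|I|\le\e^{-8}$.

Fix a real $\phi\in C_c^\infty(0.99,1.01)$ which equals one near $1$, and put $f_\lambda=\phi(D/\lambda)f$. For low frequencies put $f_\circ=\chi(D/\delta)f$ if $\alpha>0$. If $\alpha<0$, use instead the $\ell^2$-valued function
\[
f_\circ=(\pi_\mu(D)f)_{\mu=\delta,\delta/2,\dots},\qquad \pi_\mu(\xi)=\omega'(\xi)^{1/2}\psi(\xi/\mu).
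\]
Here $\psi\in C_c^\infty(\frac12,2)$ is real and $\sum_{j\in\mathbb Z}\psi(2^j\xi)^2=1$ for $\xi>0$.

An \emph{annular piece} of frequency $\lambda\gtrsim1$ is a function $\varphi(\pm D/\lambda)u$, where $\varphi$ is $\phi$ or a fixed narrower real cutoff supported in $\{\phi=1\}$. It is a superposition of translates of $u_\lambda$ or $\overline{u_\lambda}$. A \emph{low piece} is $u_\circ$, a component of it, or a conjugate of these. Its radius $\delta$ may be replaced by $\delta/K$, with $K$ a fixed power of two. In estimates, low pieces are assigned the frequency $1$. A piece $f$ of frequency $\lambda$ satisfies
\begin{equation}\label{bern}
\|f\|_{L^\infty}\lesssim\e\lambda^{-\kappa-1},\qquad\text{and}\qquad\|f\|_{L^\infty_tL^2_x}\lesssim\e a_\lambda\ \text{ if $f$ is annular}.
\end{equation}
For low pieces this uses $\alpha>-1$. By Proposition~\ref{mbound}, the pieces of $w$ obey the same bounds, and $\|w\|_{L^2_x}\lesssim\e$. If $\alpha<0$ and $\sigma\lesssim1$, then $\chi(D/\sigma)u$ is a superposition of translates of pieces with weight $O(\sigma^{\gamma/2})$.

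Fix an arbitrarily small $\e_1>0$. Let $X,Y\ge1$ be the least constants such that
\begin{align}
\|u_\lambda\,\tau_hu_\mu\|_{L^2}&\le X\e\,a_\lambda\mu^{-\kappa},&&\delta\le\mu\le0.9\lambda,\label{X1}\\
\|\partial_x(u_\lambda\,\tau_h\overline{u_\mu})\|_{L^2}&\le X\e\,a_\lambda\lambda^{1-\kappa},&&0.9\lambda\le\mu\le\lambda,\label{X2}\\
\|w_\lambda\,\tau_hw_\mu\|_{L^2}&\le Y\e^2a_\lambda\mu^{-\kappa},&&\delta\le\mu\le0.9\lambda,\label{Y}
\end{align}
for all $\lambda\ge1$ and $h\in\R$, \emph{all} $\e\in[\e_1,1]$, and \emph{all} $\e$-controlled solutions with $|I|\le\e^{-8}$. We include in \eqref{X1} and \eqref{Y} the same bounds with $u_\circ$ and $w_\circ$ as second factors and $\mu=1$. By \eqref{bern}, all these inequalities hold with constants $O(\e^{-4})$. Hence $X$ and $Y$ are finite.

The restriction $\lambda\ge1$ is relaxed by scaling. For a fixed power of two $K$, the solution \eqref{scaling} is $K^{N+1}\e$-controlled, with the envelope $\min(\lambda,K)^{-N}a_{\lambda/K}$, $\lambda\ge1$. Its time interval is a union of boundedly many intervals of the permitted length. So if $\e_1\le\e\le K^{-N-1}$, then \eqref{X1}--\eqref{Y} hold, up to a constant factor, for $\lambda\ge1/K$ and with $\delta/K$ in place of $\delta$, also in the definition of $w$. Moreover, a low piece splits into a low piece of smaller radius and finitely many annular ones.

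We may therefore use \eqref{X1}--\eqref{Y} at all frequencies $\gtrsim1$, provided that the radius of the low pieces is small compared with $\lambda$. Only finitely many values of $K$ will occur. From now on we assume $\e_1\le\e\le\e_0$, where $\e_0$ is small enough for all of them. No implicit constant depends on $\e_0$ or $\e_1$.

\subsection{Products of pieces}
Two pieces are \emph{separated} if the moduli of their frequencies differ by a factor of at least $1+c$, for a fixed $c>0$.

\begin{lemma}\label{L2}
Let $f_1,\dots,f_n$ be translates of pieces of $u$, with frequencies $\lambda_j$, listed in decreasing order with the low pieces last. Let $f_1$ be annular, and put $\Gamma=a_{\lambda_1}\lambda_n(\lambda_2\cdots\lambda_n)^{-\kappa-1}$. Then $\|f_1\cdots f_n\|_{L^2}$ is bounded by a constant times
\begin{itemize}
\item[(a)] $\e X\Gamma$, if $n=2$ and the pieces are separated;
\item[(b)] $\e(\e X+X^{2/3})\Gamma$, if $n=3$;
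\item[(c)] $\e^3X\Gamma$, if $n\ge4$;
\item[(d)] $\e^3(X+Y)\Gamma$, if $n=3$ and either $f_3$ is low or $\lambda_3\le0.9\lambda_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is \eqref{X1} unless $\lambda_2>0.9\lambda_1$. In that case conjugate so that the two frequencies have opposite signs. The product then has frequency $\sim\lambda_1$, and \eqref{X2} applies.

If $f_1$ and $f_n$ are separated, (b) and (c) follow from (a) and \eqref{bern}. Otherwise all the frequencies are comparable. For $\varrho=|u_\lambda|^2$ we use the Gagliardo--Nirenberg inequalities
\[
\|\varrho\|_{L^3_x}^3\lesssim\|\partial_x\varrho\|_{L^2_x}^{4/3}\|\varrho\|_{L^1_x}^{5/3},\qquad
\|\varrho\|_{L^4_x}^4\lesssim\|\partial_x\varrho\|_{L^2_x}^{2}\|\varrho\|_{L^1_x}^{2}.
\]
Together with \eqref{X2} and $|I|\le\e^{-8}$ they give
\[
\|u_\lambda\|_{L^6}^3\lesssim\e X^{2/3}a_\lambda\lambda^{-2\kappa-4/3},\qquad
\|u_\lambda\|_{L^8}^4\lesssim\e^3Xa_\lambda\lambda^{-3\kappa-2}.
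\]
This proves (b) and (c).

For (d), replace $f_1$ and $f_3$ by the corresponding pieces of $w$. The new product is $O(\e^3Y\Gamma)$ by \eqref{Y} and \eqref{bern}. In the difference, at least one of the two is a piece of $B$. This replaces a factor of frequency $\mu$ by two factors of dyadic frequency $\sigma\gtrsim\mu$. By Proposition~\ref{mbound} the weight is $O(\mu)$, while $\Gamma$ is multiplied by $O(\sigma^{-\kappa-1})$. Apply (c) and sum over $\sigma$.
\end{proof}

A symbol \emph{has a gap} if $k_1\ge(1+c)k_n$ on its support. It \emph{has two gaps} if $k_1\ge(1+c)k_{n-1}$ and $k_2\ge(1+c)k_n$ there. The latter means that no $n-1$ of the moduli are nearly equal. The \emph{dyadic parts} of a symbol are obtained from an inhomogeneous Littlewood--Paley partition in each variable. We denote their frequencies by $\lambda_1\ge\dots\ge\lambda_n\ge1$.

\begin{lemma}\label{L1}
Let $p$ be a dyadic part with $\|p\|_W\le1$, supported where $k_1\sim k_2\gtrsim1$. Put $\Theta=a_{\lambda_1}^2\lambda_{n-1}\lambda_n(\lambda_3\cdots\lambda_n)^{-\kappa-1}$.
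\begin{itemize}
\item[(a)] If $n=4$ and $p$ has two gaps, then $\|[p]\|_{L^1}\lesssim\e^2X^2\Theta$.
\item[(b)] If $n=5$ and $p$ has a gap, or if $n\ge6$, then $\|[p]\|_{L^1}\lesssim\e^2(\e X^2+X^{5/3})\Theta$.
\item[(c)] If $n=5$ and $p$ has two gaps, if $n=6$ and $p$ has a gap, or if $n\ge7$, then $|\iint[p]\,dx\,dt|\lesssim\e^4X(X+Y)\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
A fine partition of unity reduces $[p]$ to products $f_1\cdots f_n$ of translated pieces which have the same gaps, with $f_1$ and $f_2$ annular. We divide the factors into two groups, one containing $f_1,f_{n-1}$ and the other containing $f_2,f_n$. We then apply the Cauchy--Schwarz inequality and Lemma~\ref{L2}. The two numbers $\Gamma$ have product $\sim\Theta$.

With two gaps, both of these pairs are separated, which gives (a). With one gap, at least one pair is separated, because
\begin{equation}\label{ratio}
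\frac{k_1}{k_{n-1}}\cdot\frac{k_2}{k_n}\ge\frac{k_1}{k_n}.
\end{equation}
Taking that pair as one group proves (b) for $n=5$ and (c) for $n=6$. Groups of $3$ and $n-3$ factors give (b) for $n\ge6$ and (c) for $n\ge7$.

In (c) with $n=5$, only products whose frequencies can sum to zero contribute. Three of the five frequencies have the same sign, so $3k_5\le2k_1$. By \eqref{ratio}, one pair has ratio at least $(3/2)^{1/2}>6/5$. Join $f_3$ to it and use Lemma~\ref{L2}(d). Use Lemma~\ref{L2}(a) for the other pair.
\end{proof}

For $\lambda\gtrsim1$, consider symbols supported where $k_1\sim k_2\gtrsim\lambda$. Such a symbol, or its form, belongs to $\M_n(\lambda)$, respectively to $\M_n^+(\lambda)$ when $n\ge4$, if its dyadic parts satisfy
\[
\|p\|_W\lesssim\frac{\lambda_1}{\lambda}\lambda_3\cdots\lambda_n,\qquad\text{respectively}\qquad
\|p\|_W\lesssim\frac{\lambda_1}{\lambda}\,\frac{(\lambda_3\cdots\lambda_n)^2}{\lambda_{n-1}\lambda_n}.
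\]
Thus $\M_n\subset\M_n^+$, with equality for $n=4$. Since $\kappa>1$,
\[
\sum_{\lambda_1\gtrsim\lambda}\ \sum_{\lambda_3,\dots,\lambda_n}\frac{\lambda_1}{\lambda}a_{\lambda_1}^2(\lambda_3\cdots\lambda_n)^{1-\kappa}\lesssim a_\lambda^2 .
\]
Hence \emph{Lemma~\ref{L1} holds for $p\in\M_n^+(\lambda)$ with $a_\lambda^2$ in place of $\Theta$}. In either class, \eqref{bern} also gives
\begin{equation}\label{fixed}
\|[p](t)\|_{L^1_x}\lesssim\e^na_\lambda^2 .
\end{equation}
Both classes are preserved by smooth cutoffs that are homogeneous of degree zero. We need two further rules.
\begin{itemize}
\item[(M1)] Replacing one argument by $B$ maps $\M_n(\lambda)$ to $\M_{n+1}(\lambda)$.
\item[(M2)] If $p\in\M_n^+(\lambda)$ is supported where $k_1\sim k_n$, then $\N[p]\in\M_{n+1}^+(\lambda)$.
\end{itemize}
In (M1), a frequency $\lambda_j$ is replaced by two frequencies $\sigma\gtrsim\lambda_j$ at the cost $\lambda_j$. The product $\lambda_3\cdots\lambda_n$ grows by the factor $\min(\sigma,\lambda_1)^2/\lambda_j\gtrsim\lambda_j$, and the sum over $\lambda_j$ is geometric. In (M2), a dyadic part at frequency $k$ produces the norm $O((k/\lambda)k^{2n-5})$, and $n$ of the new frequencies are $\gtrsim k$.

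\section{The modified densities}\label{s:dens}
We construct local conservation laws from symmetric symbols $r(\xi_1,\xi_2)$ of two kinds.

In the \emph{annular case}, $\lambda\ge\delta$ and $A\subset[\lambda/2,2\lambda]$ is an interval. The symbol $r$ is a smooth complex function of $\xi/\lambda$, supported where $\xi_1\xi_2<0$ and $|\xi_1|,|\xi_2|\in A$. The construction is linear in $r$, and the constants depend on finitely many derivatives of $r(\lambda\,\cdot)$.

In the \emph{low case}, $\lambda=1$ and $A=[0,8\delta]$. If $\alpha>0$, we take $r=\chi(\xi_1/\delta)\chi(\xi_2/\delta)$, so that $[r](w,w)=w_\circ^2$. If $\alpha<0$, we take for $r$ the symmetrisation of $v_{12}^{-1}\sum_\mu\pi_\mu(\xi_1)\pi_\mu(-\xi_2)$, so that $[vr](w,w)=|w_\circ|^2$.

Let $A'$ be the $c\lambda$-neighbourhood of $A$, where $c>0$ is any fixed small number.

\begin{proposition}\label{density}
There is an identity $\partial_t\rho=\partial_xJ+S$ with
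\[
\rho=[r](w,w)+\rho',\qquad J=[vr](w,w)+J',
\]
which has the following properties.
\begin{itemize}
\item[(i)] $\|\rho(t)\|_{L^1_x}\lesssim\e^2a_\lambda^2$ and $\|S\|_{L^1}\lesssim\e^2X^2a_\lambda^2$.
\item[(ii)] $\rho'$ and $J'$ are sums of forms in $\M_n(\lambda)$, $3\le n\le5$. The one exception is the cubic part of $J'$ in the low case. It is a superposition, of finite weight, of products of three translated pieces with frequencies in $A'$.
\item[(iii)] On the support of a cubic term of $\rho'$ or $J'$, one modulus is in $A'$, and the other two are in $A'$ or have ratio at least $\frac32$. At each point of the support of a quartic term, some modulus is in $A'$ or $k_1\ge\frac32k_4$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{weq},
\begin{equation}\label{start}
\partial_t[r](w,w)-\partial_x[vr](w,w)=-[r](w,\partial_x[1-\theta])+2[r](w,\N B).
\end{equation}
If $r$ is smooth, put $r_0=r$. In the low case with $\alpha<0$, $r$ is a symbol of order zero which is singular at the origin, and $r(\xi,-\xi)=\frac12$ for small $\xi\ne0$. We then choose $r_0$ smooth, symmetric, constant near the origin, supported in $|\xi_1|,|\xi_2|\le3\delta$, and equal to $r$ on $\xi_{12}=0$. With $\ell=\xi_2(r-r_0)/\xi_{12}$ we have
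\[
[r](w,\partial_x[1-\theta])=[r_0](w,\partial_x[1-\theta])+\partial_x[\ell](w,[1-\theta]),
\]
and the last term is included in the flux.

To see that this is allowed, note that the parts of $\ell$ at $|\xi|\sim\sigma\lesssim\delta$ have bounded $W$-norm. Their first argument can be replaced by $\chi(D/C\sigma)w$. This has weight $O(\sigma^{\gamma/2})$ for the term $u$ and $O(\sigma^\gamma)$ for the term $B$. So the sum over dyadic $\sigma$ converges, and the flux satisfies (ii) and (iii). The same factor $\sigma^\gamma$ compensates for the singularity of $r$ in the last term of \eqref{start}.

\subsection*{The cubic terms}
Let $q_3$ be the symmetrised symbol of $-[r_0](u,\partial_x[1-\theta])$. It is $\lambda$ times a smooth compactly supported function of $\xi/\lambda$. On its support one modulus is in $A$, and the other two are in $A$ or have ratio at least $2$. We solve
\begin{equation}\label{div3}
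q_3=i\Sigma f-i\Omega b
\end{equation}
with a partition of unity which is so fine that $b$ and $f$ satisfy (iii) with room to spare.

Where $\Sigma\neq0$ we divide by $\Sigma$. Near the origin $q_3$ is a constant multiple of $\Sigma$, and we do the same. Near points with $\Sigma=0$ and $\xi_1\xi_2\xi_3\ne0$ we divide by $\Omega$, using (R1). Up to permutations, the remaining points are $(k,-k,0)$ with $k\sim\lambda$. There $q_3$ vanishes, by the symmetry of $r_0$. Locally, therefore, $q_3=\Sigma F_1+\xi_3F_2$ with smooth $F_1,F_2$ of size one. By \eqref{Omega} we can take
\[
b=\frac{iF_2}{|\xi_3|^\alpha-v_{12}},\qquad f=v_{12}b-iF_1 .
\]
As in Proposition~\ref{mbound}, the dyadic parts satisfy $\|b\|_W\lesssim\lambda_3$ and $\|f\|_W\lesssim1$.

Add $[b]$ to the density and $[f]$ to the flux. The source becomes $Q+2[r](B,\N B)$, where
\begin{equation}\label{Q}
Q=2[r](u,\N B)-[r_0](B,\partial_x[1-\theta])+\N[b].
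\end{equation}
Each term of $Q$ has the quartic support property in (iii). For $\N[b]$ this holds because $\N$ alters only one argument.

The symbol of $Q$ is odd on $\Sigma=0$. Indeed, $r$ and $r_0$ enter there only through the even function $r(\xi,-\xi)$. Thus $q_3$ is odd on $\Sigma=0$, and $b=iq_3/\Omega$ is even there.

\subsection*{The transport terms}
We claim that
\begin{equation}\label{transport}
Q\in\partial_x\M_4(\lambda)+\M_4(\lambda),
\end{equation}
with a flux supported where $k_4\ll k_1$. In the low case no flux is needed, since the dyadic parts of \eqref{Q} have norm $O(\lambda_1)$. In the annular case write
\begin{equation}\label{g}
Q=\N[g]+[r](B,\partial_x[\theta]),\qquad [g]=2[r](u,B)+[b].
\end{equation}
The form $[r](B,\partial_x[\theta])$ has dyadic norms $O(\lambda^2)$ and all frequencies $\gtrsim\lambda$, so it is in $\M_4(\lambda)$.

Consider one dyadic part of $g$, with $\xi_j$ at frequency $\lambda_j$. The explicit formulas give $\lambda_3\lesssim\lambda\lesssim\lambda_1\sim\lambda_2$ and
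\begin{equation}\label{gbound}
\|g\|_W\lesssim\lambda_3,\qquad \|\partial_{\xi_j}(\xi_jg)\|_W\lesssim\lambda_1\lambda_3/\lambda\quad\text{if }\lambda_j\gg1 .
\end{equation}
In the $j$th argument of $\N[g]$, expand $u^2$ into Littlewood--Paley products $P_\nu u\,P_{\nu'}u$. The terms with $\nu,\nu'\gtrsim\lambda_j$ have norm $O(\lambda_j\lambda_3)$, and their two lowest frequencies have product $\gtrsim\lambda_j\lambda_3$. They sum to an element of $\M_4(\lambda)$.

In the other terms the $j$th argument is $-\partial_x(uP_\nu u)$ with $\nu\ll\lambda_j$. Let $\eta$ be the frequency of $P_\nu u$, and $\mathbf e_j$ the $j$th unit vector. By \eqref{gbound} the symbol is
\[
-i(\xi_j+\eta)g(\xi+\eta\mathbf e_j)=-i\xi_jg(\xi)+O_W(\nu\lambda_1\lambda_3/\lambda).
\]
For fixed $\nu\ll\lambda_1$, the sum of those $\xi_j$ with $\lambda_j\gg\nu$ differs from the total frequency by a sum of variables of size $O(\nu)$. These terms therefore add up to $-\partial_x(P_\nu u\,[g])$, plus a form of norm $O(\nu\lambda_1\lambda_3/\lambda)$. The two lowest frequencies of that form are $\nu$ and $\lambda_3$. This proves \eqref{transport}, and also the same statement for $\N[g]$.

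\subsection*{The quartic terms}
Split the $\M_4$-part of \eqref{transport} with homogeneous cutoffs. The part with two gaps goes into $S$, and is bounded by Lemma~\ref{L1}(a). The rest lies near points at which three moduli equal some $k\sim k_1$.

If $\Sigma\ne0$ at such a point, divide by $i\Sigma$ and put the result into the flux. If $\Sigma=0$, the point is a permutation of $\pm(k,k,k,-3k)$ or of the \emph{diagonal} point $(k,-k,k,-k)$. In the first case (R2) gives $|\Omega|\sim k^{1+\alpha}\gtrsim1$. We then cancel the term by adding its quotient by $-i\Omega$ to the density. These divisions preserve $\M_4(\lambda)$ and do not enlarge supports.

Near the diagonal the source equals $Q$, and it vanishes unless $k\in A'$. Thus $k\sim\lambda$. We rescale to $\lambda=1$, which takes out a factor $\lambda^{1-\alpha}$. In each term of \eqref{Q} a derivative falls on a product of two factors. Let $\zeta$ be their total frequency, and let $\zeta'=\Sigma-\zeta$. If $\zeta$ is near $\pm2k$, the symbol is smooth. If $\zeta$ is near zero, the symbol is $\zeta F(\xi,|\zeta|^\gamma)$ or $\zeta F(\xi,|\zeta'|^\gamma)$ with $F$ smooth. The second type reduces to the first, up to a flux, because $\zeta=\Sigma-\zeta'$.

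The symmetrised symbol of $Q$ is odd on $\Sigma=0$, and a diagonal point is a permutation of its negative. So the symbol vanishes on the diagonal, and then so does the sum of its smooth terms. That sum is thus a combination of $\xi_{12}$, $\xi_{34}$ and $\xi_{14}$ with smooth coefficients. After relabelling, it remains to treat symbols
\[
\zeta F(\xi,|\zeta|^\gamma),\qquad\zeta=\xi_{34},\quad\zeta'=\xi_{12},\quad \xi_1,\xi_3>0>\xi_2,\xi_4 .
\]

Put $\bar k=\frac14(\xi_1-\xi_2+\xi_3-\xi_4)$. Since $\omega''\ne0$, the functions $(\bar k,\zeta,\zeta',d)$ are smooth coordinates near the diagonal. Taylor's formula in $\xi$, with the last argument of $F$ fixed, gives
\[
F=F_0(\bar k,|\zeta|^\gamma)+\zeta F_1+\zeta'F_2+dF_3 .
\]
We multiply this by a cutoff which equals one on the support of $F$ and is invariant under exchange of the pairs $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$. For the last three terms we use
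\[
\zeta^2=\zeta\Sigma-\zeta\zeta',\qquad \zeta d=\Omega-v_{12}\Sigma .
\]
The function $G(\bar k,\zeta)=\zeta F_0(\bar k,|\zeta|^\gamma)$ is odd in $\zeta$. By exchanging the pairs we may replace it by
\[
\tfrac12\big(G(\bar k,\zeta)+G(\bar k,\zeta')\big)=\frac\Sigma2\int_0^1\partial_\zeta G\big(\bar k,t\zeta-(1-t)\zeta'\big)\,dt .
\]
Here $\partial_\zeta G(\bar k,\zeta)$ is a smooth function of $\bar k$ and $|\zeta|^\gamma$.

We now apply Lemma~\ref{wiener} and undo the scaling. The diagonal part of $Q$ equals
\[
[i\Sigma f_4-i\Omega b_4+\xi_{12}\xi_{34}s_4],
\]
where $f_4$, $b_4$, $s_4$ are supported near the diagonal with moduli in $A'$. Their $W$-norms are $O(\lambda^{-\alpha})$, $O(\lambda^{-2\alpha})$ and $O(\lambda^{-1-\alpha})$. Add $[b_4]$ to the density and $[f_4]$ to the flux; both are in $\M_4(\lambda)$. The last term goes into $S$. Two applications of \eqref{X2} bound it in $L^1$ by $C\e^2X^2a_\lambda^2$.

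\subsection*{The quintic terms}
What is left is $2[r](B,\N B)$, together with $\N$ applied to the quartic corrections. The first has dyadic norms $O(\lambda^2\lambda_1)$ and four frequencies $\gtrsim\lambda$, so it is in $\M_5^+(\lambda)$. The others are in this class by (M2). The part with a gap goes into $S$, by Lemma~\ref{L1}(b). Where all five moduli are nearly equal we have $|\Sigma|\sim k_1$, and division by $i\Sigma$ gives a flux in $\M_5(\lambda)$.

Finally, the bound for $\rho$ follows from \eqref{bern} and \eqref{fixed}. In the low case with $\alpha<0$ we also use $\|[r](w,w)\|_{L^1_x}\lesssim\sum_\mu\|\psi(D/\mu)w\|_{L^2_x}^2\lesssim\e^2$.
\end{proof}

\section{The interaction estimates}\label{s:int}

\begin{proposition}\label{interaction}
For suitable $\delta$ and $\e_0$ one has $X+Y\lesssim1$, uniformly in $\e_1$. Moreover, let $f$ and $\tilde f$ be separated pieces of $w$. Assume that $f$ is annular of frequency $\lambda\ge1$, and that $\tilde f$ either has frequency $\mu\in[\delta,\lambda]$ or equals $w_\circ$, with $\mu=1$. Then
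\begin{equation}\label{wbil}
\|f\,\tau_h\tilde f\|_{L^2}\lesssim\e^2a_\lambda\mu^{-\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{density} to an annular $r$ at frequency $\lambda\ge1$. Apply it also to a symbol $\tilde r$ which is annular at frequency $\mu\le\lambda$, or low with $\mu=1$. The densities and sources are integrable, and the fluxes are continuous and vanish at infinity. Hence
\begin{multline*}
\frac{d}{dt}\iint_{y<x}\rho(x)\,\tau_h\tilde\rho(y)\,dy\,dx=\int(\rho\,\tau_h\tilde J-J\,\tau_h\tilde\rho)\,dx\\
+\iint_{y<x}\big(S(x)\,\tau_h\tilde\rho(y)+\rho(x)\,\tau_h\tilde S(y)\big)\,dy\,dx .
\end{multline*}
By (i), the integral of $\rho\,\tau_h\tilde J-J\,\tau_h\tilde\rho$ over $I\times\R$ is $O(\e^4X^2a_\lambda^2a_\mu^2)$. The part of this integral that contains no primed term is
\[
\mathcal D=\iint[d\;r(\xi_1,\xi_2)\tilde r(\xi_3,\xi_4)](w,w,\tau_hw,\tau_hw)\,dx\,dt .
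\]

In the other parts we expand $w=u+B$. By (ii) and (M1) we obtain products of total degree at least five. Each is a form in $\M_n(\lambda)$ times a translated form in $\M_{\tilde n}(\mu)$, with a coefficient $O(1+\lambda^\alpha)$. If $\tilde r$ is low, the second factor is a superposition of products of pieces with the same weights, but its leading pieces may be low. The proof of Lemma~\ref{L1} still applies, since the first factor supplies two annular pieces.

Let $\sigma_+\gtrsim\lambda$ and $\sigma_-\gtrsim\mu$ be the larger and the smaller of the leading frequencies of the two factors. Each of them occurs twice. Let $\nu_1,\nu_2,\dots$ be the other frequencies. The two lowest frequencies have product $\lesssim\sigma_-\nu_1$. So the sum of the weights times $\Theta$ is at most a constant times
\[
\sum\frac{\sigma_+\sigma_-}{\lambda\mu}\,a_{\sigma_+}^2\sigma_-^{-2\kappa-1}\prod_i\nu_i^{1-\kappa}\lesssim a_\lambda^2\mu^{-2\kappa-1}.
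\]
Quintic terms always have a gap near $\Sigma=0$. Lemma~\ref{L1}(b) therefore gives
\begin{equation}\label{D1}
|\mathcal D|\lesssim\e^2(\e X^2+X^{5/3})(1+\lambda^\alpha)a_\lambda^2\mu^{-2\kappa-1}.
\end{equation}

Suppose now that $A'$ and $\tilde A'$ are separated. A quintic term is a primed cubic term of one density or flux times a quadratic term of the other. If four of its moduli were nearly equal, then two moduli of the cubic term would be nearly equal and close to the other band. This is excluded by (iii), so the term has two gaps. A sextic term has, again by (iii), either a modulus in each band or a gap within one factor. So it has a gap, and Lemma~\ref{L1}(c) gives
\begin{equation}\label{D2}
|\mathcal D|\lesssim\e^4X(X+Y)(1+\lambda^\alpha)a_\lambda^2\mu^{-2\kappa-1}.
\end{equation}

\subsection*{Separated annular pieces}
Let $\Phi$ be the product of the four cutoffs for which $[\Phi](w,w,\tau_hw,\tau_hw)=|f|^2|\tau_h\tilde f|^2$. Since $\omega'$ is strictly monotone, $|d|\sim\lambda^\alpha+\mu^\alpha$ near the support of $\Phi$. Expand $(\lambda^\alpha+\mu^\alpha)/d$ there in a Fourier series in $(\xi_1/\lambda,\xi_2/\lambda,\xi_3/\mu,\xi_4/\mu)$. The coefficients decay rapidly, uniformly in $\lambda$ and $\mu$. This writes $\Phi/d$ as a sum of products $r\tilde r$. Since $(1+\lambda^\alpha)/(\lambda^\alpha+\mu^\alpha)\lesssim\mu$, summing \eqref{D2} yields
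\begin{equation}\label{far}
\|f\,\tau_h\tilde f\|_{L^2}^2\lesssim\e^4X(X+Y)a_\lambda^2\mu^{-2\kappa}.
\end{equation}

\subsection*{The low piece}
Let $\tilde r$ be low. If $\alpha>0$, choose $r$ so that $[vr](w,w)=|w_\lambda|^2$. If $\alpha<0$, choose it so that $[r](w,w)=|w_\lambda|^2$. Write $d=v_{34}-v_{12}$ in $\mathcal D$. One of the two resulting terms is $\pm\|w_\lambda\tau_hw_\circ\|_{L^2}^2$.

The other term is a superposition of products of two translates of $w_\lambda$ and two translates of $w_\circ$, up to conjugation. Its weight is at most $C(\delta/\lambda)^\gamma$, with $C$ independent of $\delta$. For $\alpha>0$ this follows from the integral formula for $v$ and Lemma~\ref{wiener}. For $\alpha<0$ it follows by summing $\mu^\gamma$ over the components of $w_\circ$. So this term is at most $C\delta^\gamma\sup_h\|w_\lambda\tau_hw_\circ\|_{L^2}^2$. We fix $\delta$ with $C\delta^\gamma\le\frac12$, take the supremum over $h$, and absorb the term. Thus \eqref{far} holds for $\tilde f=w_\circ$ too.

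\subsection*{Nearby frequencies}
Let $0.9\lambda\le\mu\le\lambda$ and
\[
\Phi=\phi(\xi_1/\lambda)\phi(-\xi_2/\lambda)\phi(\xi_3/\mu)\phi(-\xi_4/\mu).
\]
Expand $-\Phi\,\xi_{14}/z$, which is smooth and of size $\lambda^{2-\alpha}$, into products $r\tilde r$. By \eqref{dz}, its product with $d$ equals $\Phi\,\xi_{14}^2$ on $\Sigma=0$. Hence \eqref{D1} gives
\begin{equation}\label{near}
\|\partial_x(w_\lambda\tau_h\overline{w_\mu})\|_{L^2}^2\lesssim\e^2(\e X^2+X^{5/3})a_\lambda^2\lambda^{2-2\kappa}.
\end{equation}

\subsection*{Closing the estimates}
A product of two pieces of $w$ differs from the same product for $u$ by terms containing $B$. We sum these as in the proof of Lemma~\ref{L2}(d), now using parts (b) and (c). The difference is $O(\e(\e X+X^{2/3})a_\lambda\mu^{-\kappa})$ in $L^2$, and a derivative costs a factor $\lambda$.

Combine this with \eqref{Y}, \eqref{far} and \eqref{near} for $\e\le\e_0$. For $\e\ge\e_0$ use the constants $O(\e^{-4})$. Since $X$ and $Y$ are the least constants, we obtain
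\begin{align*}
X&\le C\big(\e_0^{-4}+\e_0Y+\e_0^{1/2}X+X^{5/6}\big),\\
Y&\le C\big(\e_0^{-4}+X+(XY)^{1/2}\big).
\end{align*}
The second inequality gives $Y\lesssim\e_0^{-4}+X$. Insert this in the first and fix $\e_0$ small. Since $X$ is finite, $X$ and $Y$ are bounded independently of $\e_1$. Then \eqref{wbil} follows from \eqref{far}.
\end{proof}

As $\e_1$ was arbitrary, the estimates of Section~\ref{s:multi} now hold for all $0<\e\le\e_0$, with $X,Y\sim1$.

\section{The energy estimates}\label{s:en}

\begin{proposition}\label{energy}
There are a constant $\lambda_0$ and functionals $E_\lambda$, $\lambda\ge\lambda_0$, such that every $\e$-controlled solution with $\e\le\e_0$ and $|I|\le\e^{-8}$ satisfies, for $t,t'\in I$,
\[
\big|E_\lambda(u(t))-\|u_\lambda(t)\|_{L^2_x}^2\big|\lesssim\e^3a_\lambda^2,\qquad
|E_\lambda(u(t))-E_\lambda(u(t'))|\lesssim\e^4a_\lambda^2 .
\]
\end{proposition}

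\begin{proof}
All forms in this proof are integrated in $x$. We therefore restrict symbols to $\Sigma=0$, and say that they belong to a class if some extension does. We take $\lambda_0$ so large that $k_2\ge2$ on all the supports below.

Let $\zeta$ be a tuple of linear functions of $\xi$. Call a symbol on a region $|\xi|\sim k$ \emph{regular in $\zeta$, of size $M$}, if it equals
\begin{equation}\label{regular}
\sum_lG_l(\zeta)F_l(\xi/k),\qquad G_l\text{ even},\qquad\sum_l\|G_l\|_W\|F_l\|_{C^j}\lesssim_jM\ \text{ for all } j.
\end{equation}
Products of regular symbols are regular, and the sizes multiply. By Lemma~\ref{wiener}, $m$ is regular in $\xi_{12}$ near $(k,-k)$, of size $k^{-\alpha}\le k$.

\subsection*{The cubic correction}
Take $r$ with $[r]=|u_\lambda|^2$, and let $g$ be the symmetrised symbol in \eqref{g}. The cubic terms in $\frac d{dt}\int([r]+[g])$ cancel. With $\beta(\xi)=\frac12\phi(|\xi|)^2$, this means that
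\[
g=-\frac1{3\Omega}\sum_{j=1}^3\xi_j\beta(\xi_j/\lambda),\qquad
\frac d{dt}\int([r]+[g])\,dx=\int\N[g]\,dx=\int[q_4]\,dx .
\]
The symbol $g$ is even. The symmetrised symbol $q_4$ is odd, and it lies in $\M_4(\lambda)$ by the proof of \eqref{transport}.

Near $(k,-k,0)$ with $k\gtrsim\lambda$, the sum in the formula for $g$ equals $\xi_3(\beta(\xi_3/\lambda)+F(\xi/k))$ with $F$ smooth. Also $\Omega=\xi_3(|\xi_3|^\alpha-v_{12})$. So $g$ is regular in $\xi_3$ there, of size $k^{-\alpha}$.

\subsection*{The quartic correction}
The symbol $q_4$ is the sum of
\[
-\tfrac i4\,\xi_{12}\big(g(\xi_{12},\xi_3,\xi_4)-g(\xi_{34},\xi_1,\xi_2)\big)
\]
and the corresponding terms for the other two pairings of the indices. Since $g$ is even and symmetric, the bracket vanishes when $\xi_{13}=0$ or $\xi_{14}=0$.

Near $(k,-k,k,-k)$ this bracket is regular in $\xi_{12}$. In its expansion \eqref{regular}, subtract from each $F_l$ its value at $\xi_{14}=0$, keeping $\xi_{12}$ and $\xi_{13}$ fixed. This shows that the displayed term is $\xi_{12}\xi_{14}$ times a symbol regular in $\xi_{12}$. The pairing $14|23$ is treated in the same way. The term for $13|24$ is smooth, and it vanishes when $\xi_{12}=0$ or $\xi_{14}=0$. By \eqref{dz}, $q_4/\Omega$ is therefore a sum of a symbol regular in $\xi_{12}$ and a symbol regular in $\xi_{14}$, both of size $k^{-2\alpha}\le k^2$. Near $\pm(k,k,k,-3k)$ it is smooth and of the same size, by (R2).

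Let $\Psi_4$ be an even, symmetric, homogeneous cutoff which equals one near these rays and their permutations, and is supported close to them. Set
\[
e_4=i\Psi_4q_4/\Omega,\qquad q=(1-\Psi_4)q_4 .
\]
Then $e_4\in\M_4(\lambda)$ is even, and $q$ has two gaps. We write
\begin{equation}\label{E4}
\begin{aligned}
\frac d{dt}\int([r]+[g]+[e_4])\,dx&=\int([q]+\N[e_4])\,dx\\
&=\int[q](w,w,w,w)\,dx+\sum_{n=5}^8\int[q_n]\,dx .
\end{aligned}
\end{equation}
Here $[q_n]$ is the part of degree $n$ of $\N[e_4]+[q]-[q](w,w,w,w)$. The symbols $q_n$ are odd, and they belong to $\M_n^+(\lambda)$ by (M1) and (M2).

The first term on the right of \eqref{E4} is estimated as in Lemma~\ref{L1}(a), using \eqref{wbil} for both pairs. Its time integral is $O(\e^4a_\lambda^2)$.

\subsection*{The quintic correction}
Suppose five frequencies sum to zero and four of them have modulus $k$. Up to order and sign, they are
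\[
(k,k,k,k,-4k),\qquad(k,k,k,-k,-2k)\qquad\text{or}\qquad(k,-k,k,-k,0).
\]
Let $\Psi_5$ be an even, symmetric, homogeneous cutoff around the first two families. By (R2), $e_5=i\Psi_5q_5/\Omega$ is an even symbol in $\M_5^+(\lambda)$. Define
\[
E_\lambda=\int([r]+[g]+[e_4]+[e_5])\,dx .
\]
The first assertion of the proposition follows from \eqref{fixed}.

The derivative of $E_\lambda$ is the right side of \eqref{E4}, with $q_5$ replaced by $q_5'=(1-\Psi_5)q_5$ and $[q_6]$ replaced by $[q_6']=[q_6]+\N[e_5]$. The new symbols are odd and lie in $\M^+_5(\lambda)$ and $\M^+_6(\lambda)$. By Lemma~\ref{L1}(c), all terms contribute $O(\e^4a_\lambda^2)$, except the parts of $q_5'$ and $q_6'$ near the permutations of
\begin{equation}\label{last}
(k,-k,k,-k,0)\qquad\text{and}\qquad(k,-k,k,-k,k,-k).
\end{equation}

\subsection*{The remaining terms}
We localise to a small neighbourhood of \eqref{last}, with $k\gtrsim\lambda$ in a dyadic range, using even symmetric cutoffs. The localised symbol $p$ is still odd. It is a finite sum of products. Each product has one factor $g$ or one term of $e_4$. Its other factors are copies of $m$, sums of frequencies, and the smooth functions $1-\Psi_4$, $1-\Psi_5$ and $\Psi_5/\Omega$.

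The arguments of these factors are partial sums of the $\xi_j$, so each is close to an integer multiple of $k$. Smoothness at scale $k$ can fail only through partial sums close to zero. Up to sign, such a sum is either the small frequency in the quintic case or the sum of two frequencies of opposite signs. The index sets in one product arise from successive substitutions. Up to taking complements they are therefore nested or disjoint, and distinct pairs among them are disjoint. After relabelling each product separately, its small partial sums are, up to sign, among
\[
\zeta_1=\xi_{12},\qquad\zeta_2=\xi_{34},\qquad\zeta_3=-\zeta_1-\zeta_2 .
\]
Here $\zeta_3=\xi_5$ if $n=5$, and $\zeta_3=\xi_{56}$ if $n=6$.

Every factor is regular in $\zeta=(\zeta_1,\zeta_2)$. This was shown above, except when all three arguments of $g$ are small. In that case the factor is the even function $g(\zeta_1,\zeta_2,\zeta_3)$. By \eqref{gbound}, its $W$-norm on $|\zeta|\lesssim k$ is $O(k)$. Each $g$, each $m$ and each sum of frequencies has size at most $k$. The factor $e_4$ has size at most $k^2$, and $\Psi_5/\Omega$ has size at most one. So each product is regular of size $k^{n-2}$.

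Let $\iota$ be the map which sends each pair $(\xi_{2j-1},\xi_{2j})$ to $(-\xi_{2j},-\xi_{2j-1})$, and which sends $\xi_5$ to $-\xi_5$ if $n=5$. It is a permutation composed with $\xi\mapsto-\xi$. It reverses $\zeta$ and fixes the differences within the pairs. Since $p$ is odd, we may replace each product by its odd part. Since permutations do not change the form, we may then replace it by its odd part under $\iota$. In \eqref{regular} this replaces $F_l$ by $\frac12(F_l-F_l\circ\iota)$, which vanishes at $\zeta=0$.

By Taylor's formula, we are left with symbols $k^{-1}\xi_{12}\,\tilde p$ and $k^{-1}\xi_{34}\,\tilde p$, supported near \eqref{last}, with $\|\tilde p\|_W\lesssim k^{n-2}$. Apply \eqref{X2} to the differentiated pair. Together with the factor $k^{-1}$ it contributes $\e a_kk^{-\kappa}$.

For $n=5$, Lemma~\ref{L2}(d) applies to the other three factors. After summation over the pieces of the small frequency, they contribute $\e^3a_kk^{-\kappa-1}$. For $n=6$, the other four factors contribute $\e^3a_kk^{-3\kappa-2}$, by Lemma~\ref{L2}(c). The total is at most a constant times
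\[
\sum_{k\gtrsim\lambda}\e^4a_k^2\big(k^{2-2\kappa}+k^{2-4\kappa}\big)\lesssim\e^4a_\lambda^2 ,
\]
where $k$ is dyadic. This completes the proof.
\end{proof}

\section{Proof of the main result}\label{s:final}
We use the classical local theory, which rests on the skew-adjointness of $|D|^\alpha\partial_x$; see \cite{Sa,ABFS,LPS}. For $s>\frac32$, data in $H^s$ give a unique solution in $C([0,T];H^s)$, with $T$ bounded below in terms of their norm. The solution depends continuously on the data, conserves the $L^2$-norm, and keeps any higher Sobolev regularity of the data.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume first that $u_0\in H^\infty$. For $\lambda\ge1$ define
\[
\lambda^Na_\lambda=\max\Big\{\frac1\lambda,\ \sup_{\mu=1,2,4,\dots}\min\Big(\frac\lambda\mu,\frac\mu\lambda\Big)\frac{\mu^N}{\e}\|1_{\mu\le|D|<2\mu}u_0\|_{L^2}\Big\}.
\]
This is an envelope, and $\sum\lambda^{2N}a_\lambda^2\lesssim1$, where the sum is over dyadic $\lambda\ge1$. Put
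\[
R(t)=\sup_{\lambda>0}a_\lambda^{-1}\|1_{|D|\ge\lambda}u(t)\|_{L^2_x}.
\]
Then $R(0)\lesssim\e$ and $\|u(t)\|_{H^N}\lesssim R(t)$. The function $R$ is continuous, because $a_\lambda\ge\lambda^{-N-1}$ for $\lambda\ge1$.

Suppose that $R\le M\e\le\e_0$ on $[0,T]$. Divide $[0,T]$ into at most $1+T(M\e)^8$ intervals of length at most $(M\e)^{-8}$, and add the increments of $E_\lambda$. Proposition~\ref{energy} gives
\[
\|u_\lambda(t)\|_{L^2_x}^2\lesssim\big(\e^2+(M\e)^3+T(M\e)^{12}\big)a_\lambda^2,\qquad\lambda\ge\lambda_0 .
\]
Since $u$ is real, $\|1_{|D|\ge\lambda}u\|_{L^2_x}^2\lesssim\int_{\lambda/2}^\infty\|u_\nu\|_{L^2_x}^2\,d\nu/\nu$. We use this for $\lambda\ge2\lambda_0$, and conservation of the $L^2$-norm for smaller $\lambda$. It follows that
\[
R(t)^2\le C_1^2\,\e^2\big(1+M^3\e+M^{12}\e^{10}T\big),
\]
where $C_1$ is independent of $M$ and may be taken so that $R(0)\le C_1\e$. Choose $M=2C_1$ and $\e_*=\min(M^{-3},\e_0/M)$. For $\e\le\e_*$ and $T\le M^{-12}\e^{-10}$ we get $R\le\sqrt3\,C_1\e<M\e$. By continuity and the local theory, the solution exists on $[0,M^{-12}\e^{-10}]$ and satisfies $\|u(t)\|_{H^N}\lesssim\e$ there.

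For general $u_0\in H^N$, apply this to the data $1_{|D|\le j}u_0$ and let $j\to\infty$. By continuous dependence, $u$ satisfies the same bound for as long as it exists in this interval. Hence it exists on the whole interval. The equation then gives $u\in C^1([0,T];H^{N-2})$.
\end{proof}

\end{document}
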